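\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\eps{\varepsilon}
\newcommand\vt{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remarks*}{Remarks}

\numberwithin{equation}{section}

\begin{document}

\title[Totally integrable Riemannian billiards]{Totally integrable Riemannian billiards without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

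\begin{abstract}
By theorems of Bialy, a convex billiard on a surface of constant curvature whose whole phase space is foliated by non-contractible invariant curves is a round disc. This paper shows that in variable curvature such total integrability does not force rotational symmetry. Every infinitesimal deformation of a simple rotationally symmetric metric on the disc that satisfies the necessary first-order condition is tangent to a smooth family of totally integrable metrics. In particular, there are geodesic discs, arbitrarily close to the Euclidean one and without Killing fields, whose billiard is smoothly conjugate to the Euclidean billiard and has the same marked length spectrum. Moreover, every finite jet of a Riemannian metric occurs in some totally integrable geodesic disc.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Let $D$ be the closed unit disc in $\mathbb{C}$, and for a real function $\lambda\in C^\infty(D)$ put
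\[
g_\lambda:=e^{2\lambda}|dz|^2 .
\]
Every smooth Riemannian disc is isometric to one of this form. The metric is {\em simple} if the boundary has positive geodesic curvature, every geodesic reaches the boundary, and there are no conjugate points. Simplicity is an open condition, and it implies that any two points are joined by a unique geodesic, which is minimizing; see \cite[Chapter 3]{PSU}.

A billiard trajectory follows geodesics and reflects elastically at $\partial D$. We record an impact by its position $e^{ix}$ and by the angle $\vt$ between the outgoing ray and the counterclockwise tangent. The {\em billiard map} sends each impact to the next, and is a diffeomorphism of the annulus $(\RR/2\pi\ZZ)\times[0,\pi]$. The billiard is {\em totally integrable} if this annulus is foliated by non-contractible invariant curves.

Bialy \cite{Bialy1} proved that the only totally integrable convex tables in the Euclidean plane are discs, and he later extended this to the hemisphere and the hyperbolic plane \cite{Bialy2}. In variable curvature, every rotationally symmetric table is totally integrable. On the other hand, Oliffson Kamphorst, Pinto-de-Carvalho and Vieira Morais \cite{KPV} showed that a geodesic disc need not be, and by \cite{Circ} non-integrability is dense among geodesic discs. The latter paper asks which properties a metric must have if the billiard in a geodesic disc is to be totally integrable. The answer that would extend Bialy's theorems is rotational symmetry.

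We show that this answer is wrong, even near the Euclidean disc, and that no condition on the finite jets of the metric can take its place. We also determine exactly in which directions a simple rotationally symmetric metric can be deformed without losing total integrability.

\subsection{Examples}

Call two billiards {\em equivalent} if their billiard maps are conjugate by a smooth diffeomorphism of the closed annulus, isotopic to the identity, and corresponding periodic trajectories have equal lengths.

\begin{example}[Rotationally symmetric tables] \label{ex:radial}
Let $\lambda_0=\lambda_0(r)$ be radial, where $z=re^{i\beta}$, and suppose that $g_{\lambda_0}$ is simple. Then $\rho(r):=re^{\lambda_0(r)}$ satisfies $\rho'>0$ on $[0,1]$, because a zero of $\rho'$ would give a closed geodesic. The angle $\vt$ is preserved, so the billiard is totally integrable. Euclidean discs, hyperbolic discs, and spherical caps smaller than a hemisphere are of this kind.
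\end{example}

Fix such a $\lambda_0$. We call $f\in C^\infty(D)$ {\em admissible} if its integral along each periodic billiard trajectory of $g_{\lambda_0}$ is unchanged when the trajectory is rotated about $0$. We write $\bar f$ for the average of $f$ over all rotations.

\begin{example} \label{ex:harmonics}
For $f=\re(F(r)e^{im\beta})$ with $m\geq 1$, admissibility amounts to $\lfloor m/2\rfloor$ linear conditions on $F$, as will be seen in Section \ref{sec:linear}. There is no condition when $m=1$. When $m=2$, the integral of $f$ over each diameter must vanish. Thus
\[
f(z)=(3-5|z|^2)\re (z^2)
\]
is admissible for the Euclidean disc.
\end{example}

\subsection{The main result}

\begin{theorem} \label{thm:main}
Let $\lambda_0$ be radial with $g_{\lambda_0}$ simple, and let $N$ be a finite-dimensional space of admissible functions. There is a smooth map $\eta$ from a neighborhood of $(0,0)$ in $N\times\RR$ to $C^\infty(D)$ such that the functions
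\[
\lambda=\lambda_0+\eps f+\eps^2\eta(f,\eps)
\]
have the following properties.
\begin{enumerate}[(a)]
\item The metric $g_\lambda$ is simple, and its billiard is equivalent to that of the rotationally symmetric metric $g_{\lambda_0+\eps\bar f}$. In particular, it is totally integrable.
\item If all functions in $N$ are even, then $\eta$ can be chosen so that $(D,g_\lambda)$ is a geodesic disc centered at $0$.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cor:main}
\begin{enumerate}[(i)]
\item Every simple rotationally symmetric metric $g_{\lambda_0}$ is a $C^\infty$ limit of metrics which have no nonzero Killing field, for which $D$ is a geodesic disc, and whose billiard is equivalent to that of $g_{\lambda_0}$.
\item Every finite jet of a two-dimensional Riemannian metric occurs, in suitable coordinates, at an interior point of a simple geodesic disc whose billiard is equivalent to that of a Euclidean disc.
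\end{enumerate}
\end{corollary}

\begin{remarks*}
(i) Admissibility is necessary. In a totally integrable table, the largest perimeter of an inscribed geodesic $q$-gon with winding number $p$ and a vertex at $e^{ix}$ does not depend on $x$. Its first variation at $\lambda_0$ is the integral of $f$ along the periodic trajectory through $e^{ix}$. This is the Melnikov obstruction used in \cite{RR,KPV}. By Theorem \ref{thm:main}, it is the only obstruction.

(ii) Equivalent billiards have the same marked length spectrum. Hence this spectrum does not determine the Euclidean disc among nearby Riemannian discs. By contrast, the boundary distance function determines a simple metric up to isometry \cite{PU2}.

(iii) The result is perturbative, and the metrics obtained are $C^\infty$. We do not prove that they can be taken real-analytic, and we do not classify all totally integrable discs.
\end{remarks*}

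\subsection{Related literature}

Bialy's theorem is the billiard counterpart of Hopf's theorem on tori without conjugate points \cite{Hopf}; a second proof is due to Wojtkowski \cite{Woj}. For Euclidean tables that are foliated by caustics only near the boundary, see the recent preprint \cite{OpenAI}. The classical integrable tables in variable curvature are the Liouville tables \cite{PT,GIT}. Corsi and Kaloshin \cite{CK} constructed a non-separable metric on the torus whose geodesic flow is integrable on an open part of phase space.

The statement of Theorem \ref{thm:main}, and the plan of combining integral geometry with the Nash--Moser theorem, are modeled on Guillemin's theorem on Zoll surfaces \cite{Guillemin}; see also \cite{AMN}. The identity in Lemma \ref{lem:range} is a form of the formula of Pestov and Uhlmann \cite{PU1} for the range of the X-ray transform, and it is proved with the fiberwise Fourier series of \cite{GK}. Our norms on $C^\infty(D)$ are close to the Zernike scales studied by Monard \cite{Monard}. Lemma \ref{lem:cohomology} adapts the standard solution of the cohomological equation for a skew shift \cite{Katok}.

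Two further ingredients are needed. The first is a set of tame estimates that hold up to the grazing rays. The second is the observation that every obstruction to integrability can be moved, by adding a coboundary, into a cone of frequencies on which the X-ray transform of every nearby metric is surjective up to a smoothing error.

\subsection{Organization of the paper}

Section \ref{sec:prelim} sets up the function spaces. In Section \ref{sec:distance} we show that the boundary distance function depends tamely on the metric, and in Section \ref{sec:generating} we parametrize the generating functions of integrable maps. The theorem is proved by making these two functions equal. Section \ref{sec:linear} solves the linearization of this equation, and Section \ref{sec:proof} solves the equation itself. Corollary \ref{cor:main} is deduced in Section \ref{sec:jets}.

\section{Tame maps and function spaces} \label{sec:prelim}

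We use Hamilton's terminology \cite{Hamilton}. A continuous map $\cF$ between graded Fr\'echet spaces is {\em tame} if, locally, there is an $s_0$ such that
\[
\|\cF(P)\|_s\leq C_s(1+\|P\|_{s+s_0})\qquad\mbox{for all $s$}.
\]
It is {\em smooth tame} if it is smooth and all its derivatives are tame. The smooth functions on a compact manifold, graded by the $C^s$ norms, form a tame space, and so does the image of a tame linear projection of such a space. The value of $s_0$ may change from line to line, but it never depends on $s$.

Smooth tame maps are closed under composition. The following operations on smooth data on compact manifolds are smooth tame: differentiation, integration, products, composition, inversion of a diffeomorphism, solving an implicit equation near a nondegenerate solution, and solving an ordinary differential equation over a bounded time interval. This is the standard calculus of \cite[Part II]{Hamilton}. For the last two operations, one differentiates the equation $s$ times. The top derivative enters linearly and the other terms are bounded by interpolation, after which one divides or applies Gronwall's inequality. The derivatives with respect to the data solve equations of the same kind.

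We need two theorems from \cite{Hamilton}.
\begin{enumerate}
\item[(H1)] (Theorem II.3.1.1) If a smooth tame family of linear maps is invertible and the family of inverses is tame, then the family of inverses is smooth tame.
\item[(H2)] (Theorem III.1.1.3) If the derivative of a smooth tame map between tame spaces has a smooth tame family of right inverses, then the map has a smooth right inverse near each point of its image.
\end{enumerate}

\begin{proposition} \label{prop:IFT}
Let $X_1,X_2,X'$ be tame spaces, and let $\cF$ be a smooth tame map from a neighborhood of $P_0\in X_1\times X_2$ to $X'$, with $\cF(P_0)=0$. Suppose that $D\cF(P)$ has a smooth tame family of right inverses with values in $X_1\times\{0\}$. Let $N\subset\ker D\cF(P_0)$ be finite-dimensional. Then there is a smooth map $\zeta$ from a neighborhood of $(0,0)$ in $N\times\RR$ to $X_1\times\{0\}$ such that
\[
\cF\big(P_0+\eps\xi+\eps^2\zeta(\xi,\eps)\big)=0 .
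\]
\end{proposition}

\begin{proof}
By Taylor's formula, $\eps^{-2}\cF(P_0+\eps\xi+\eps^2\zeta)$ equals
\[
H(\xi,\eps,\zeta):=D\cF(P_0)\zeta+\int_0^1(1-t)\,D^2\cF(P_0+t\eps\xi')\{\xi',\xi'\}\,dt,
\]
where $\xi':=\xi+\eps\zeta$. The map $H$ is smooth tame near the origin, and its derivative in $\zeta$ is the restriction of $D\cF(P_0+\eps\xi+\eps^2\zeta)$ to $X_1\times\{0\}$. Hence (H2) applies to $(\xi,\eps,\zeta)\mapsto(\xi,\eps,H)$. Evaluate the resulting right inverse at $(\xi,\eps,0)$.
\end{proof}

The ordinary $C^s$ norms on $D$ are unsuitable here, because a chord of length $t$ lies within a distance of order $t^2$ from the boundary. Instead, we regard a function on $D$ as a function on the sphere $S^2=\{(z,h):|z|^2+h^2=1\}$ that is even in $h$. Let $\cD$ be the space of smooth real functions of this kind, graded by the norms of $C^s(S^2)$. It is a tame space, and so is its subspace $\cD_{\rm rad}$ of radial functions.

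\begin{lemma} \label{lem:polynomial}
\begin{enumerate}[(i)]
\item As Fr\'echet spaces, $\cD=C^\infty(D)$. The partial derivatives $\partial_1,\partial_2$ are tame on $\cD$. So is the pullback from $\cD$ to $C^\infty(S^3)$ under $(z,h,k)\mapsto z$, where $S^3=\{|z|^2+h^2+k^2=1\}$.
\item Write a smooth function on the torus that is even in its first variable $\phi$ as $W(\cos\phi,\alpha)$. The map sending it to the function $W(c,\alpha)$ on $\{c^2+h^2+k^2=1\}\times S^1$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $f\in\cD$ in spherical harmonics, $f=\sum_j f_j$. Each $f_j$ is even in $h$, so it is a polynomial of degree at most $j$ on $D$, and $\sup|f_j|\leq C_s(1+j)^{2-s}\|f\|_s$. Markov's inequality gives $\sup_D|\nabla f_j|\leq Cj^2\sup_D|f_j|$. By Bernstein's inequality, the $C^s$ norm of a polynomial of degree $j$ on a sphere is at most $C_s(1+j)^s$ times its supremum. Summing over $j$ proves (i). For (ii), expand in the functions $\cos(j\phi)e^{il\alpha}$ and apply Bernstein's inequality to the Chebyshev polynomials $T_j(c)$.
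\end{proof}

Next we introduce functions of chords. Call a smooth function on $\RR^2$ {\em antiperiodic} if it changes sign when $2\pi$ is added to either variable. We use three tame spaces, all graded by the $C^s$ norms:
\begin{itemize}
\item $\cA$: real antiperiodic functions with $E(y,x)=-E(x,y)$;
\item $\cS$: purely imaginary antiperiodic functions with $w(y,x)=w(x,y)$;
\item $\cU$: smooth real functions $v(x,\omega)$ that are $2\pi$-periodic in $x$, even in $\omega$, and satisfy $v(x,\omega+2\pi)=-v(x,\omega)$.
\end{itemize}
Define the coboundary operator $\delta:\cU\to\cA$ by
\[
\delta v(x,y):=v(y,y-x)-v(x,y-x).
\]
Put $\psi:=(x+y)/2$, $\varphi:=(y-x)/2$ and $e_{m,n}:=e^{i(m\psi+n\varphi)}$. Each $E\in\cA$ has an expansion
\[
E=\sum_{m\in\ZZ}E_m(\varphi)e^{im\psi}=\sum_{m+n\ \rm odd}E_{m,n}e_{m,n},\qquad E_{m,-n}=-E_{m,n}.
\]
Let $\cB\subset\cA$ consist of the functions whose frequencies lie in
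\[
\Lambda:=\{(m,n): m+n \mbox{ is odd, and } m=0 \mbox{ or } 2|m|<|n|<3|m|\}.
\]

\begin{lemma} \label{lem:cohomology}
There are a tame linear projection $Q$ of $\cA$ onto $\cB$ and a tame linear map $\Sigma:\cA\to\cU$ such that
\[
E=QE+\delta\Sigma E .
\]
Moreover, $QE=0$ if and only if $E_0\equiv0$ and $E_m$ vanishes on $(\pi/m)\ZZ$ for every $m\neq0$.
\end{lemma}

\begin{proof}
Put $(QE)_{0,n}:=E_{0,n}$, and for $(m,n)\in\Lambda$ with $m\neq 0$ put
\[
(QE)_{m,n}:=\sum_{l\in\ZZ}E_{m,n+2lm}.
\]
This sum is at most $C_s|m|^{1-s}\|E\|_s$ in absolute value for $s\geq2$, and $|n|<3|m|$, so $Q$ is tame. The range $2|m|<|n|<3|m|$ contains exactly one member of each residue class modulo $2m$, except for the classes of $0$ and $m$. Over those two classes the coefficients of $E$ sum to zero by antisymmetry. Therefore $Q$ is a projection, and all class sums of $E':=E-QE$ vanish. The class sums of $E$ and the values of $E_m$ on $(\pi/m)\ZZ$ are related by a discrete Fourier transform, which proves the last assertion.

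For $m\neq0$ and odd $n$, set
\[
v_{m,n}:=\sum_{l\geq0}E'_{m,n+(2l+1)m}=-\sum_{l\geq0}E'_{m,n-(2l+1)m},
\]
and let $\Sigma E:=\sum v_{m,n}e^{i(mx+n\omega/2)}$. Using the sum whose indices move away from zero, we get $|v_{m,n}|\leq C_s(|m|+|n|)^{1-s}\|E'\|_s$, so $\Sigma$ is tame. The two formulas give $v_{m,-n}=v_{m,n}$ and $v_{-m,-n}=\overline{v_{m,n}}$, so $\Sigma E\in\cU$. Finally, $(\delta\Sigma E)_{m,n}=v_{m,n-m}-v_{m,n+m}=E'_{m,n}$.
\end{proof}

\section{The boundary distance function} \label{sec:distance}

From now on $\lambda_0$ is as in Theorem \ref{thm:main}, and $\lambda$ lies in a small neighborhood of $\lambda_0$ in $\cD$. A unit tangent vector is described by its base point $z$ and its Euclidean direction $e^{i\alpha}$. On the boundary we use the coordinates $(x,\vt)$ given by
\[
z=e^{ix},\qquad \alpha=x+\pi/2+\vt ,
\]
now for all real $\vt$. Inward vectors have $0<\vt<\pi$, and outward vectors have $-\pi<\vt<0$. Let $e^{iY(x,\vt)}$ be the other endpoint of the geodesic determined by $(x,\vt)$, where $Y$ is continuous and $Y(x,0)=x$. For the Euclidean metric, $Y=x+2\vt$.

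\begin{proposition} \label{prop:geometry}
\begin{enumerate}[(i)]
\item The function $Y$ is smooth, $Y_\vt>0$, and $Y(x,\vt+\pi)=Y(x,\vt)+2\pi$. Let $\Theta(x,\cdot)$ be the inverse of $Y(x,\cdot)$. Both $Y$ and $\Theta$ are smooth tame functions of $\lambda$.
\item There is a unique $d_\lambda\in\cA$ such that $d_\lambda(x,y)$ is the distance from $e^{ix}$ to $e^{iy}$ when $0\leq y-x\leq2\pi$. The map $\lambda\mapsto d_\lambda$ is smooth tame.
\item For $w\in\cS$ there is a smooth function $w^\sharp(z,\alpha)$ that is constant along oriented geodesics, changes sign under $\alpha\mapsto\alpha+\pi$, and equals $w(x,Y(x,\vt))$ on the boundary. The map $(\lambda,w)\mapsto w^\sharp\in C^\infty(S^2\times S^1)$ is smooth tame.
\end{enumerate}
\end{proposition}

Here and below, a function that differs from a fixed linear function by a periodic one is measured by the norms of the difference.

\begin{proof}
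{\em Step 1. A flow on a closed manifold.} In Euclidean arclength, geodesics satisfy $z'=e^{i\alpha}$ and $\alpha'=\kappa$, where $\kappa:=\nabla\lambda\cdot ie^{i\alpha}$ and the dot is the Euclidean inner product. Put
\[
A:=z\cdot e^{i\alpha},\qquad B:=A'=1+\kappa\,(z\cdot ie^{i\alpha}).
\]
Where $A=0$ we have $B=1+z\cdot\nabla\lambda$, and this is positive by Example \ref{ex:radial}. So each geodesic has exactly one point with $A=0$, which we call its {\em apex}. The radius $|z|$ decreases before the apex and increases after it.

On $S^3\times S^1$, with coordinates $(z,h,k,\alpha)$, consider the system
\begin{equation} \label{eq:flow}
\dot z=ke^{i\alpha},\qquad \dot\alpha=k\kappa,\qquad \dot k=-A,\qquad \dot h=0 .
\end{equation}
It preserves $|z|^2+k^2$. By Lemma \ref{lem:polynomial}, its vector field, and hence its flow over a bounded time interval, is a smooth tame function of $\lambda$.

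Start at a point of $M:=\{k=0\}=S^2\times S^1$, and let $A_0$ be the initial value of $A$. Since $\dot A=Bk$,
\[
k=-A_0\sigma,\quad A=A_0\dot\sigma,\qquad\mbox{where}\quad \ddot\sigma=-B\sigma,\quad \sigma(0)=0,\quad \dot\sigma(0)=1 .
\]
Let $\tau_1$ and $\tau_2$ be the first positive zeros of $\dot\sigma$ and $\sigma$. If $A_0=0$, the initial point is at rest and $B$ is a positive constant, so these zeros exist. If $A_0\neq0$, the trajectory lies on the closed curve that doubly covers the part of the geodesic inside the initial radius. This curve contains no rest point, so it is a periodic orbit. The trajectory reaches the apex at time $\tau_1$ and returns to the initial radius at time $\tau_2$. In both cases the zeros are simple, because $B>0$ at the apex. Hence $\tau_1,\tau_2\in C^\infty(M)$ are smooth tame functions of $\lambda$.

\medskip
{\em Step 2. Proof of (i) and (ii).} On the boundary torus $\{h=k=0\}$ we have $A_0=-\sin\vt$ and $z(\tau_2)=e^{iY}$. Thus $Y$ is smooth and is a smooth tame function of $\lambda$. Differentiating
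\[
e^{iY}-e^{ix}=\sin\vt\int_0^{\tau_2}\sigma e^{i\alpha}\,dt
\]
at $\vt=0$ gives $Y_\vt(x,0)=\int_0^{\tau_2}\sigma\,dt>0$. For $0<\vt<\pi$ we have $Y_\vt\neq0$, since there are no conjugate points. The system \eqref{eq:flow} has the symmetry $(k,\alpha)\mapsto(-k,\alpha+\pi)$, so $e^{iY}$ is $\pi$-periodic in $\vt$. As no geodesic returns to its starting point, $Y$ increases by exactly $2\pi$ over a period. This proves (i).

Define $d_\lambda(x,y)$ to be $\int_0^{\tau_2}e^{\lambda}k\,dt$, computed along the trajectory from $(x,\Theta(x,y))$. This is the length of the chord if $0\leq y-x\leq2\pi$, and minus the length if $-2\pi\leq y-x\leq0$. It is antiperiodic by the symmetry just mentioned, and so it belongs to $\cA$. This proves (ii).

\medskip
{\em Step 3. Proof of (iii).} At the apex, $z=-ice^{i\alpha}$ for some $c\in[-1,1]$, and the pair $(c,\alpha)$ determines the oriented geodesic. The values of $(c,h,k,\alpha)$ at time $\tau_1$ define a map
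\[
J:M\to\{c^2+h^2+k^2=1\}\times S^1 ,
\]
which is a smooth tame function of $\lambda$. On the boundary torus $h=0$, so there we can write $(c,k)=(\cos\phi,\sin\phi)$. This gives a map of tori $J_0:(x,\vt)\mapsto(\phi,\alpha)$.

We claim that $J_0$ is a diffeomorphism. It is enough to check this for $\lambda=\lambda_0$, when $\phi$ and $\alpha-x$ depend only on $\vt$. Extend $\rho$ as an odd function. Clairaut's relation and the formula for $k$ read
\[
\rho(\cos\phi)=\rho(1)\cos\vt,\qquad \sin\phi=\sigma(\tau_1)\sin\vt .
\]
So $\vt\mapsto\phi$ is a bijection of the circle, with derivative $\rho(1)/(\rho'(\cos\phi)\sigma(\tau_1))>0$. The claim follows.

Since $w$ is symmetric, the function $b(x,\vt):=w(x,Y(x,\vt))$ takes the same value at the entry vector and the exit vector of a geodesic. The images of these two vectors under $J_0$ are of the form $(\phi,\alpha)$ and $(-\phi,\alpha)$. Therefore $b\circ J_0^{-1}=W(\cos\phi,\alpha)$ for some $W$. Regard $W(c,\alpha)$ as a function on the target of $J$, and put $w^\sharp:=W\circ J$. By Lemma \ref{lem:polynomial}(ii), this is a smooth tame function of $(\lambda,w)$. It is even in $h$ and depends only on the oriented geodesic. It changes sign when the orientation is reversed, because $b(x,\vt+\pi)=-b(x,\vt)$.
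\end{proof}

We write $I_\lambda:\cD\to\cA$ for the derivative of $\lambda\mapsto d_\lambda$. By the first variation formula,
\begin{equation} \label{eq:first-variation}
I_\lambda f(x,y)=\int_{\gamma_{x,y}}f,\qquad -\partial_xd_\lambda(x,y)=e^{\lambda(e^{ix})}\cos\Theta(x,y)
\end{equation}
for $0\leq y-x\leq2\pi$. Here $\gamma_{x,y}$ is the geodesic from $e^{ix}$ to $e^{iy}$, with $g_\lambda$-arclength. Thus $I_\lambda$ is the X-ray transform.

For an antiperiodic function $w$, define $\Pi_\lambda w$ as follows: expand $w(x,Y(x,\vt))$ in a Fourier series in $\vt$, keep the terms of positive frequency, and substitute $\vt=\Theta(x,y)$. Only odd frequencies occur, so $\Pi_\lambda w$ is again antiperiodic.

\begin{lemma} \label{lem:range}
There is a smooth tame family of linear maps $R_\lambda:\cS\to\cD$ such that
\[
I_\lambda R_\lambda w\,(x,y)=\Pi_\lambda w(y,x)-\Pi_\lambda w(x,y).
\]
\end{lemma}

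\begin{proof}
Write $w^\sharp=\sum_{j\ \rm odd}w_j(z)e^{ij\alpha}=w_++w_-$, according to the sign of $j$. The geodesic vector field
\[
X=e^{-\lambda}\Big(e^{i\alpha}\big(\partial_z+i\lambda_z\partial_\alpha\big)+e^{-i\alpha}\big(\partial_{\bar z}-i\lambda_{\bar z}\partial_\alpha\big)\Big)
\]
changes frequencies in $\alpha$ by $\pm1$. Since $Xw^\sharp=0$, the function $Xw_+=-Xw_-$ has only frequencies that are both nonnegative and nonpositive. Hence it is the function of $z$ given by
\[
R_\lambda w:=e^{-2\lambda}\partial_{\bar z}(e^\lambda w_1).
\]
It is real because $\overline{w_+}=-w_-$. It is a smooth tame function of $(\lambda,w)$ by Proposition \ref{prop:geometry}(iii) and Lemma \ref{lem:polynomial}(i). The geodesic $\gamma_{x,y}$ enters at $(x,\Theta(x,y))$ and exits at $(y,\Theta(y,x))$. Integrating $Xw_+$ along it proves the identity for $0<y-x<2\pi$, and both sides are antiperiodic.
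\end{proof}

\section{Generating functions of integrable billiards} \label{sec:generating}

By Proposition \ref{prop:geometry}, we may use $(x,y)=(x,Y(x,\vt))$ as coordinates on the closed phase annulus. The annulus becomes the strip $0\leq y-x\leq2\pi$, modulo translation by $(2\pi,2\pi)$. The billiard map sends $(x,y)$ to $(y,y')$, where
\begin{equation} \label{eq:reflection}
\partial_2d_\lambda(x,y)+\partial_1d_\lambda(y,y')=0 .
\end{equation}
By \eqref{eq:first-variation}, this equation has only one solution $y'\in[y,y+2\pi]$.

Let $\mu\in\cD_{\rm rad}$ be close to $\lambda_0$. The billiard map of $g_\mu$ is
\[
T(x,y)=(y,2y-x),
\]
and $d_\mu(x,y)=\ell(y-x)$, where $\ell=\ell_\mu$ is odd and $\ell(\omega+2\pi)=-\ell(\omega)$. By \eqref{eq:first-variation}, $\ell'(\omega)=e^{\mu(1)}\cos\Theta(0,\omega)$, with $\Theta$ taken for $g_\mu$. Hence $\ell''(\omega)/\sin(\omega/2)$ is smooth and never zero.

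For $u\in\cU$ the derivative $u_\omega$ vanishes when $\omega\in2\pi\ZZ$. Therefore
\[
U(x,\omega):=u_\omega(x,\omega)/\ell''(\omega)
\]
is smooth, even in $\omega$, and $2\pi$-periodic in both variables. Dividing numerator and denominator by $\sin(\omega/2)$, we see that $U$ is a smooth tame function of $(\mu,u)$. For small $u$, let $\omega=\omega(x,y)$ be the unique solution of
\begin{equation} \label{eq:omega}
\omega=y+U(y,\omega)-x-U(x,\omega),
\end{equation}
and define
\begin{align}
\Phi(x,y)&:=\big(x+U(x,\omega),\ y+U(y,\omega)\big), \notag\\
G_{\mu,u}(x,y)&:=\ell(\omega)+\ell'(\omega)(y-x-\omega)+u(y,\omega)-u(x,\omega). \label{eq:G}
\end{align}
By uniqueness, $\omega(y,x)=-\omega(x,y)$ and $\omega(x,y+2\pi)=\omega(x,y)+2\pi$. It follows that $G_{\mu,u}\in\cA$. It also follows that $\Phi$, a diffeomorphism close to the identity, commutes with the exchange of $x$ and $y$ and with translations by $2\pi\ZZ^2$. In particular, $\Phi$ preserves the strip, and composition with $\Phi$ preserves $\cA$ and $\cS$. Both $\Phi$ and $G_{\mu,u}$ are smooth tame functions of $(\mu,u)$. For $u=0$, the map $\Phi$ is the identity and $G_{\mu,0}=d_\mu$.

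By \eqref{eq:omega}, the derivative of the right side of \eqref{eq:G} with respect to $\omega$ is zero. Consequently,
\begin{equation} \label{eq:momenta}
\begin{split}
\partial_2G_{\mu,u}(x,y)&=\ell'(\omega)+\partial_1u(y,\omega),\\
-\partial_1G_{\mu,u}(x,y)&=\ell'(\omega)+\partial_1u(x,\omega).
\end{split}
\end{equation}
For the same reason, the derivative of $G_{\mu,u}$ with respect to $u$ in the direction $v$ is
\begin{equation} \label{eq:DG}
v(y,\omega)-v(x,\omega)=(\delta\tilde v)\circ\Phi,
\end{equation}
where $\tilde v\in\cU$ is defined by $v(x,\omega)=\tilde v(x+U(x,\omega),\omega)$.

\begin{lemma} \label{lem:conjugacy}
If $d_\lambda=G_{\mu,u}$, then $\Phi$ is an equivalence between the billiards of $g_\lambda$ and $g_\mu$.
\end{lemma}

\begin{proof}
Take $(x,y)$ in the strip, and write $\Phi(x,y)=(\theta,\theta+\omega)$, where $\omega=\omega(x,y)$. Define $y'$ by $y'+U(y',\omega)=\theta+2\omega$. Then $\omega(y,y')=\omega$ and $\Phi(y,y')=T\Phi(x,y)$, so $(y,y')$ lies in the strip. By \eqref{eq:momenta}, $y'$ solves \eqref{eq:reflection}. Thus $\Phi$ conjugates the billiard map of $g_\lambda$ to $T$.

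With $V:=u-\ell'U$, equations \eqref{eq:omega} and \eqref{eq:G} give
\begin{equation} \label{eq:lengths}
d_\lambda(x,y)=\ell(\omega)+V(y,\omega)-V(x,\omega).
\end{equation}
Along a periodic trajectory $\omega$ is constant and the terms in $V$ cancel. So corresponding trajectories have equal lengths.
\end{proof}

It therefore remains to find zeros of the smooth tame map
\[
\cF(P):=d_\lambda-G_{\mu,u}\in\cA,\qquad P=(\lambda,\mu,u)\in\cD\times\cD_{\rm rad}\times\cU,
\]
near its zero $P_0:=(\lambda_0,\lambda_0,0)$.

\section{Solution of the linearized equation} \label{sec:linear}

We begin at $P_0$. Write $I:=I_{\lambda_0}$, and let $\cB_0$ be the closure of $\cB$ in $L^2([0,2\pi]^2)$. If $\varphi=\pi p/q$ in lowest terms, the sum of $E\in\cA$ over the periodic orbit of $T$ through the point with coordinates $(\psi,\varphi)$ is
\begin{equation} \label{eq:orbit-sum}
q\sum_{m\in q\ZZ}E_m(\varphi)e^{im\psi}.
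\end{equation}
For $F\in C_c^\infty(0,1)$, rotational symmetry gives $I(F(r)e^{im\beta})=(I_mF)(\varphi)e^{im\psi}$ for some function $I_mF$.

\begin{lemma} \label{lem:dense}
\begin{enumerate}[(i)]
\item For $m\geq1$, the functionals $F\mapsto I_mF(\pi p/m)$, $1\leq p\leq m/2$, are given by linearly independent locally integrable densities on $(0,1)$. If they all vanish at $F$, then $\re(F(r)e^{im\beta})$ is admissible.
\item The space $QI(\cD)$ is dense in $\cB_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\varphi\leq\pi/2$, the chord with coordinates $(\psi,\varphi)$ has Clairaut constant $c=\ell'(2\varphi)$, which decreases from $\rho(1)$ to $0$. Its smallest radius is $r_\varphi:=\rho^{-1}(c)$. It meets the circle of radius $r>r_\varphi$ at polar angles $\psi\pm\beta_\varphi(r)$, and
\begin{equation} \label{eq:Abel}
I_mF(\varphi)=2\int_{r_\varphi}^1F(r)\cos\big(m\beta_\varphi(r)\big)\frac{e^{\lambda_0(r)}\rho(r)}{\sqrt{\rho(r)^2-c^2}}\,dr .
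\end{equation}
When $\varphi=\pi p/m$, the cosine tends to $\pm1$ as $r\downarrow r_\varphi$. This includes the case $\varphi=\pi/2$, in which $m$ is even. The supports of the densities thus have distinct left endpoints, so the densities are independent.

For every $E\in\cA$, the function $E_m$ is odd and $E_m(\varphi+\pi)=(-1)^{m+1}E_m(\varphi)$. So its values at the points $\pi p/m$, $1\leq p\leq m/2$, determine it on all of $(\pi/m)\ZZ$. Together with \eqref{eq:orbit-sum}, this proves (i). Together with Lemma \ref{lem:cohomology}, it also shows that $QI(\cD)$ contains every element of $\cB$ that has only the harmonics $\pm m$, for any $m\geq1$.

It remains to treat $m=0$. Suppose $b\in L^2(0,\pi/2)$ is orthogonal to every $I_0F$. Write $b\,|d\varphi|=\tilde b\,|dc|$, so that $\tilde b$ is integrable. By \eqref{eq:Abel} and Fubini's theorem,
\[
\int_0^t\frac{\tilde b(c)\,dc}{\sqrt{t^2-c^2}}=0\qquad\mbox{for almost every $t\in(0,\rho(1))$}.
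\]
Multiply by $t(t_1^2-t^2)^{-1/2}$ and integrate over $0<t<t_1$. The result is $\frac\pi2\int_0^{t_1}\tilde b=0$ for all $t_1<\rho(1)$. Hence $b=0$.
\end{proof}

Now let $P=(\lambda,\mu,u)$ range over a small neighborhood of $P_0$. The next estimate is the reason for the choice of $\Lambda$.

\begin{lemma} \label{lem:oscillatory}
For $(m,n)\in\Lambda$, put
\[
\Delta_{m,n}:=\Pi_\lambda(e_{m,n}\circ\Phi)-\mathbf 1_{\{n>0\}}\,e_{m,n}\circ\Phi .
\]
Then $\|\Delta_{m,n}\|_s\leq C_s(1+\|P\|_{s+s_0})\,|n|^{-4}$ for all $s$.
\end{lemma}

\begin{proof}
By complex conjugation we may assume that $n>0$. Write
\[
e_{m,n}\big(\Phi(x,Y(x,\vt))\big)=e^{i\phi(x,\vt)}.
\]
On $\Lambda$ we have $|m|<n/2$, so $\partial_y(m\psi+n\varphi)=(m+n)/2>n/4$. Since $\Phi$ is $C^1$-close to the identity and $Y_\vt>0$, there is a constant $c_0\in(0,1)$, independent of $m$, $n$ and $P$, such that $\phi_\vt\geq c_0n$.

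In the variables $(x,\vt)$ we have $\Delta_{m,n}=-\sum_{l\geq0}c_l(x)e^{-il\vt}$, where
\[
c_l(x)=\frac1{2\pi}\int_0^{2\pi}e^{i\Omega\chi}\,d\vt,\qquad \Omega:=n+l,\qquad \chi:=\frac{\phi+l\vt}{\Omega}.
\]
The functions $e^{i\Omega\chi}$ and $\nabla\chi$ are periodic. Uniformly in $m$, $n$ and $l$,
\[
\chi_\vt\geq c_0,\qquad \|\nabla\chi\|_0\leq C,\qquad \|\nabla\chi\|_s\leq C_s(1+\|P\|_{s+s_0}).
\]

Fix $j\leq s$. Then $\partial_x^je^{i\Omega\chi}=\sum_{\nu=0}^j\Omega^\nu b_\nu e^{i\Omega\chi}$, where $b_\nu$ is a sum of products of derivatives of $\nabla\chi$ of total order $j-\nu$. Integrate the $\nu$th term by parts in $\vt$ exactly $s-j+\nu+5$ times. This leaves $\Omega^{j-s-5}$ times an integral of products of derivatives of $\nabla\chi$ of total order $s+5$, divided by powers of $\chi_\vt$. By the interpolation inequalities, each such product is bounded by $C_s(1+\|\nabla\chi\|_{s+5})$. Hence
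\[
\|c_le^{-il\vt}\|_s\leq C_s(1+\|P\|_{s+s_0})\,(n+l)^{-5}.
\]
Summing over $l$ proves the estimate in the variables $(x,\vt)$. The substitution $\vt=\Theta(x,y)$ preserves it, since $\Theta$ is a tame function of $\lambda$.
\end{proof}

\begin{proposition} \label{prop:right-inverse}
Near $P_0$, the derivative $D\cF(P)$ has a smooth tame family of right inverses with values in $\cD\times\{0\}\times\cU$.
\end{proposition}

\begin{proof}
{\em Step 1. An inverse up to a smoothing error.} Split $a\in\cB$ as $a_++a_-$, according to the sign of $n$. Then $a_-(x,y)=-a_+(y,x)$ and $a_-=\overline{a_+}$. So
\[
w:=(a_--a_+)\circ\Phi
\]
belongs to $\cS$, and
\[
\Pi_\lambda w=-a_+\circ\Phi-\sum_\Lambda\sgn(n)\,a_{m,n}\Delta_{m,n}.
\]
Lemma \ref{lem:range} now gives
\begin{equation} \label{eq:parametrix}
I_\lambda R_\lambda w=a\circ\Phi+S(P)a,
\end{equation}
where
\[
S(P)a\,(x,y):=\sum_\Lambda\sgn(n)\,a_{m,n}\big(\Delta_{m,n}(x,y)-\Delta_{m,n}(y,x)\big).
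\]
Since $\sum_\Lambda|n|^{-4}<\infty$, Lemma \ref{lem:oscillatory} shows that $S(P)$ extends to a map from $\cB_0$ to $\cA$, with
\[
\|S(P)a\|_s\leq C_s(1+\|P\|_{s+s_0})\|a\|_{L^2}.
\]

\medskip
{\em Step 2. A correction of finite rank.} The operator $QS(P_0)$ is compact on $\cB_0$, so $1+QS(P_0)$ is Fredholm of index zero. Let $b_1,\dots,b_d$ be an orthonormal basis of its kernel. By Lemma \ref{lem:dense}(ii), there are $f_1,\dots,f_d\in\cD$ such that the functions $QIf_j$ span a complement of its range. Put $Za:=\sum_j\langle a,b_j\rangle f_j$. Then $1+QS(P_0)+QIZ$ is injective, and hence invertible, on $\cB_0$. Define
\begin{align*}
L(P)a&:=R_\lambda\big((a_--a_+)\circ\Phi\big)+Za,\\
K(P)a&:=Q\big((S(P)a+I_\lambda Za)\circ\Phi^{-1}\big).
\end{align*}
By \eqref{eq:parametrix},
\begin{equation} \label{eq:one-plus-K}
Q\big((I_\lambda L(P)a)\circ\Phi^{-1}\big)=a+K(P)a\qquad\mbox{for $a\in\cB$}.
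\end{equation}
The left side shows that $1+K(P)$ is a smooth tame family on $\cB$. By Step 1,
\begin{equation} \label{eq:K-bound}
\|K(P)a\|_s\leq C_s(1+\|P\|_{s+s_0})\|a\|_{L^2}\qquad\mbox{for $a\in\cB_0$}.
\end{equation}

\medskip
{\em Step 3. Inversion of $1+K(P)$.} Each function $\Delta_{m,n}\circ\Phi^{-1}$ depends continuously on $P$ in every $C^s$ norm, and Lemma \ref{lem:oscillatory} gives locally uniform summable bounds for these functions. Thus $K(P)$ is continuous in $P$ in the operator norm of $\cB_0$. It follows that $1+K(P)$ has a uniformly bounded inverse on $\cB_0$ for $P$ near $P_0$.

If $b\in\cB$ and $(1+K(P))a=b$, then $a=b-K(P)a$. By \eqref{eq:K-bound}, $a\in\cB$ and
\begin{equation} \label{eq:inverse-bound}
\|a\|_s\leq\|b\|_s+C_s(1+\|P\|_{s+s_0})\|b\|_0 .
\end{equation}
If also $(1+K(P'))a'=b'$, then
\[
(1+K(P'))(a'-a)=b'-b+(K(P)-K(P'))a .
\]
Applying \eqref{eq:inverse-bound} to this equation shows that $a$ depends continuously on $(P,b)$. So the family $(1+K(P))^{-1}$ is tame on $\cB$, and it is smooth tame by (H1).

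\medskip
{\em Step 4. The right inverse.} Given $E\in\cA$, put
\[
f:=L(P)(1+K(P))^{-1}Q(E\circ\Phi^{-1}),\qquad E':=(I_\lambda f-E)\circ\Phi^{-1}.
\]
By \eqref{eq:one-plus-K}, $QE'=0$, and so $E'=\delta\Sigma E'$. Let $v(x,\omega):=(\Sigma E')(x+U(x,\omega),\omega)$. Then \eqref{eq:DG} gives
\[
D\cF(P)(f,0,v)=I_\lambda f-E'\circ\Phi=E .
\]
The map $(P,E)\mapsto(f,0,v)$ is linear in $E$ and is a composition of smooth tame maps.
\end{proof}

\section{Proof of the main theorem} \label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Let $f\in N$. By admissibility, $f-\bar f$ has integral zero along every periodic trajectory of $g_{\lambda_0}$. So all the sums \eqref{eq:orbit-sum} vanish for $E:=I(f-\bar f)$. Hence $E_m=0$ on $(\pi/m)\ZZ$ for $m\neq0$, and $E_0\equiv0$ by continuity. Lemma \ref{lem:cohomology} gives $E=\delta\Sigma E$. Put
\[
\xi_f:=\big(f,\ \bar f,\ \Sigma E\big).
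\]
Since $G_{\mu,0}=d_\mu$, we have
\[
D\cF(P_0)\xi_f=If-I\bar f-\delta\Sigma E=0 .
\]

By Proposition \ref{prop:right-inverse}, we can apply Proposition \ref{prop:IFT} to the space $\{\xi_f:f\in N\}$, with $X_1=\cD\times\cU$ and $X_2=\cD_{\rm rad}$. We obtain zeros $(\lambda,\mu,u)$ of $\cF$ with
\[
\lambda=\lambda_0+\eps f+\eps^2\eta(f,\eps),\qquad \mu=\lambda_0+\eps\bar f,
\]
where $\eta$ is smooth. For small $\eps$ both metrics are simple, and their billiards are equivalent by Lemma \ref{lem:conjugacy}. The level curves of $\omega(x,y)$ foliate the phase annulus of $g_\lambda$ by non-contractible invariant curves.

(b) The half-turn $z\mapsto-z$ acts on $\cA$ and $\cS$ by $(x,y)\mapsto(x+\pi,y+\pi)$, and on $\cU$ by $x\mapsto x+\pi$. Its invariant functions are those with only even harmonics $m$, and they form tame spaces. All our constructions commute with the half-turn, except for the choice of $Z$. Lemma \ref{lem:dense}(ii) was proved one harmonic at a time, so it also holds for the invariant subspaces, and $Z$ can be chosen within them. We may therefore carry out the whole proof in these subspaces. Then $\lambda$ is even, and $u$, $U$ and $V$ are $\pi$-periodic in $x$.

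By \eqref{eq:omega}, $\omega(x,x+\pi)=\pi$, and so \eqref{eq:lengths} gives $d_\lambda(x,x+\pi)=\ell(\pi)$ for every $x$. The half-turn is an isometry of $g_\lambda$. It reverses the unique geodesic from $e^{ix}$ to $-e^{ix}$, so it fixes the midpoint of that geodesic. This midpoint must be $0$. Hence every boundary point is at distance $\ell(\pi)/2$ from $0$. Since all geodesics from $0$ are minimizing and reach the boundary, $D$ is the geodesic disc of this radius.
\end{proof}

\section{Tables with prescribed jets} \label{sec:jets}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Fix a point $z_0$ with $0<|z_0|<1$ and an integer $\nu\geq4$. Let $\mathrm{j}f$ denote the $\nu$-jet of $f$ at $z_0$. By the Vandermonde determinant, the functions $e^{im\beta}$ with $m=2,4,\dots,2\nu+2$ span all $\nu$-jets in the variable $\beta$. So every real $\nu$-jet at $z_0$ is the jet of a function
\[
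f=\re\sum_{m=2,4,\dots,2\nu+2}F_m(r)e^{im\beta},\qquad F_m\in C_c^\infty(0,1).
\]
The functionals in Lemma \ref{lem:dense}(i) are given by densities, so they remain independent on the functions that vanish near $r=|z_0|$. By changing each $F_m$ away from $|z_0|$, we can therefore make $f$ admissible without changing $\mathrm{j}f$. Thus there is a space $N$ of even admissible functions with $\bar f=0$ that is mapped isomorphically by $\mathrm{j}$ onto the space of all $\nu$-jets.

Apply Theorem \ref{thm:main} to $N$. The map $f\mapsto\mathrm{j}(f+\eps\eta(f,\eps))$ is a linear isomorphism when $\eps=0$. By the implicit function theorem, the image of a small closed ball in $N$ contains a fixed neighborhood $\mathcal O$ of zero for all small $\eps$. Consequently, every jet in $\mathrm{j}\lambda_0+\eps\mathcal O$ is the jet of a function $\lambda=\lambda_0+O(\eps)$ such that $(D,g_\lambda)$ is a simple geodesic disc whose billiard is equivalent to that of $g_{\lambda_0}$.

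(i) Let $\mathcal K$ be the Gaussian curvature of $g_\lambda$. The value of $d\mathcal K\wedge d|\nabla\mathcal K|^2$ at $z_0$ is a real-analytic function of $\mathrm{j}\lambda$. It is not identically zero: for $z-z_0=t_1+it_2$ and $\lambda=-t_1^3(1+t_2)/6$, it equals $2\,dt_1\wedge dt_2$. So for each small $\eps\neq0$ we can choose the jet so that this value is nonzero. A Killing field annihilates both $\mathcal K$ and $|\nabla\mathcal K|^2$. It therefore vanishes near $z_0$, and hence everywhere. Letting $\eps\to0$ proves (i).

(ii) Take $\lambda_0=0$ and fix a small $\eps\neq0$. Represent the given jet by a metric $e^{2\gamma(z)}|dz|^2$ in isothermal coordinates near $z_0$, with $\gamma(z_0)=0$. The substitution $z\mapsto z_0+t(z-z_0)$ turns this metric into $t^2e^{2\gamma_t}|dz|^2$, where $\gamma_t(z):=\gamma(z_0+t(z-z_0))$. For small $t>0$ we have $\mathrm{j}\gamma_t\in\eps\mathcal O$, so there is a function $\lambda$ as above with $\mathrm{j}\lambda=\mathrm{j}\gamma_t$. The geodesic disc $(D,t^2g_\lambda)$ has the given $\nu$-jet at $z_0$, and its billiard is equivalent to that of the Euclidean disc of radius $t$.
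\end{proof}

\begin{thebibliography}{99}

\bibitem{AMN}
{\sc L. Ambrozio, F. C. Marques} and {\sc A. Neves}, Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces. {\em arXiv:2112.01448}.

\bibitem{Bialy1}
{\sc M. Bialy}, Convex billiards and a theorem by E. Hopf. {\em Math. Z.} {\bf 214} (1993), 147--154.

\bibitem{Bialy2}
{\sc M. Bialy}, Hopf rigidity for convex billiards on the hemisphere and hyperbolic plane. {\em Discrete Contin. Dyn. Syst.} {\bf 33} (2013), 3903--3913.

\bibitem{CK}
{\sc L. Corsi} and {\sc V. Kaloshin}, A locally integrable non-separable analytic geodesic flow. {\em arXiv:1803.01222}.

\bibitem{GIT}
{\sc A. Glutsyuk, I. Izmestiev} and {\sc S. Tabachnikov}, Four equivalent properties of integrable billiards. {\em arXiv:1909.09028}.

\bibitem{Guillemin}
{\sc V. Guillemin}, The Radon transform on Zoll surfaces. {\em Adv. Math.} {\bf 22} (1976), 85--119.

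\bibitem{GK}
{\sc V. Guillemin} and {\sc D. Kazhdan}, Some inverse spectral results for negatively curved 2-manifolds. {\em Topology} {\bf 19} (1980), 301--312.

\bibitem{Hamilton}
{\sc R. S. Hamilton}, The inverse function theorem of Nash and Moser. {\em Bull. Amer. Math. Soc. (N.S.)} {\bf 7} (1982), 65--222.

\bibitem{Hopf}
{\sc E. Hopf}, Closed surfaces without conjugate points. {\em Proc. Nat. Acad. Sci. U.S.A.} {\bf 34} (1948), 47--51.

\bibitem{Katok}
{\sc A. Katok}, {\em Combinatorial Constructions in Ergodic Theory and Dynamics}, University Lecture Series 30, Amer. Math. Soc. (2003).

\bibitem{Monard}
{\sc F. Monard}, Functional relations, sharp mapping properties, and regularization of the X-ray transform on disks of constant curvature. {\em SIAM J. Math. Anal.} {\bf 52} (2020), 5675--5702.

\bibitem{Circ}
(Non) integrability of circular billiards on general surfaces. Preprint, {\em arXiv:2612.48378}.

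\bibitem{KPV}
{\sc S. Oliffson Kamphorst, S. Pinto-de-Carvalho} and {\sc C. H. Vieira Morais}, Non integrable circular billiards. {\em arXiv:2612.34771}.

\bibitem{OpenAI}
{\sc OpenAI}, Rigidity of smooth billiards with a continuous caustic collar. Preprint, 2026.

\bibitem{PSU}
{\sc G. P. Paternain, M. Salo} and {\sc G. Uhlmann}, {\em Geometric Inverse Problems, with Emphasis on Two Dimensions}, Cambridge University Press (2023).

\bibitem{PU1}
{\sc L. Pestov} and {\sc G. Uhlmann}, On characterization of the range and inversion formulas for the geodesic X-ray transform. {\em Int. Math. Res. Not.} (2004), no. 80, 4331--4347.

\bibitem{PU2}
{\sc L. Pestov} and {\sc G. Uhlmann}, Two dimensional compact simple Riemannian manifolds are boundary distance rigid. {\em Ann. of Math.} {\bf 161} (2005), 1093--1110.

\bibitem{PT}
{\sc G. Popov} and {\sc P. Topalov}, Liouville billiard tables and an inverse spectral result. {\em Ergodic Theory Dynam. Systems} {\bf 23} (2003), 225--248.

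\bibitem{RR}
{\sc R. Ram\'irez-Ros}, Break-up of resonant invariant curves in billiards and dual billiards associated to perturbed circular tables. {\em Phys. D} {\bf 214} (2006), 78--87.

\bibitem{Woj}
{\sc M. P. Wojtkowski}, Two applications of Jacobi fields to the billiard ball problem. {\em J. Differential Geom.} {\bf 40} (1994), 155--164.

\end{thebibliography}
\end{document}
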